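\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rb}{{\mathbb{R}}}
\newcommand{\Tb}{{\mathbb{T}}}
\newcommand{\Zb}{{\mathbb{Z}}}
\newcommand{\Cb}{{\mathbb{C}}}
\newcommand{\Qb}{{\mathbb{Q}}}
\newcommand{\Eb}{{\mathbb{E}}}
\newcommand{\Pb}{{\mathbb{P}}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On Conjugacy of the Singular MASAs of Weakly Mixing Transformations}
\author{Claude}
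\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the singular MASA $L(\Zb)$ in the crossed product of a weakly mixing transformation. We show that
its conjugacy class determines the transformation up to isomorphism and time reversal. This proves the
conjecture of Neshveyev and St{\o}rmer for actions of the integers.
\end{abstract}

\noindent {\bf MSC 2020}: 46L10, 46L55, 37A35

\section{Introduction}

An ergodic measure preserving transformation $T$ of a non-atomic standard probability space $X$ gives rise
to two MASAs in the hyperfinite $II_1$ factor $M_T=L^\infty(X)\rtimes_T\Zb$. By Dye's theorem, \cite{D}, the
position of the Cartan subalgebra $L^\infty(X)$ carries no information about $T$. The other MASA, $A_T$, is
generated by the unitary implementing $T$. It is singular precisely when $T$ is weakly mixing, \cite{Ni,Pa}.
This paper is concerned with how much of $T$ can be recovered from the inclusion $A_T\subseteq M_T$.

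Neshveyev and St{\o}rmer conjectured in \cite{NS} that, for free weakly mixing actions of countable abelian
groups, this inclusion determines the group and the action. They proved it under the additional hypothesis
that the isomorphism of inclusions carries one Cartan subalgebra onto an inner conjugate of the other. They
also showed that the Puk\'anszky invariant and its relatives are spectral invariants of the action, and they
singled out invariance of entropy as a weaker conjecture. Popa's work on strong rigidity, \cite{Po}, settled
the case of Bernoulli actions. Chifan and Das studied the analogous question for icc groups and answered it
for mixing extensions of free distal actions. We refer to their paper, \cite[Section 4]{CD}, for an account
of these developments.

Here we prove the conjecture for all weakly mixing actions of $\Zb$: the inclusions $A_T\subseteq M_T$ and
$A_S\subseteq M_S$ are isomorphic if and only if $T$ is isomorphic to $S$ or to $S^{-1}$, see
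Theorem \ref{main} below. Nothing is assumed about the spectrum, the entropy or the Cartan subalgebras. In
fact, the inclusion determines the implementing unitary up to a scalar and taking the adjoint. If $T$ is not
rigid then it also determines the Cartan subalgebra up to inner conjugacy, and this yields all automorphisms
of the inclusion, see Corollary \ref{autcor}.

An isomorphism of the two inclusions transports the dual action of $T$ to a circle action on $M_S$. In
Section 3 we reduce the problem to showing that this action extends to the crossed product of $S\times S$.
If $S$ has a rigid factor, the extension is built from many small steps whose errors are of second order
(Section 4). If $S$ is mildly mixing, we show that any other self-joining to which the action extends can be
replaced by one closer to independence (Section 5). The main theorem is deduced in Section 6. Three familiar
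devices enter the proofs. These are the semigroup of generalized characters of a measure, \cite{HMP}, the
alternative between uniform and non-uniform convergence of a deformation, basic in Popa's theory, \cite{Po},
and permutation of the steps of a random walk, as in the probabilistic proof of the Choquet--Deny theorem.

\section{Notation and preliminaries}

We write $\Tb=\Rb/\Zb$ and $e(s)=\exp(2\pi is)$. Traces are denoted by $\tau$, and $E_N$ is the trace
preserving conditional expectation onto $N$. A {\em system} $(C,S)$ consists of the algebra $C$ of bounded
measurable functions on a standard probability space and a trace preserving automorphism $S$ of $C$. Its
Koopman operator is $U_S$. The spectral measure $\sigma_y$ of $y\in L^2(C)$ is given by
$\hat\sigma_y(k)=\int e(k\chi)\,d\sigma_y(\chi)=\la U_S^ky,y\ra$. We always assume $C\neq\Cb$, and we denote by
$\sigma_S$ a symmetric probability measure of maximal spectral type on $L^2(C)\ominus\Cb$. The system is
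{\em weakly mixing} if $\sigma_S$ is continuous. Then $\sigma_S$-almost every $\chi$ is irrational, so that
translation by $\chi$ is ergodic on $\Tb$. This will be used repeatedly.

The crossed product $M=M_S=C\rtimes\Zb$ is generated by $C$ and a unitary $v=v_S$ with $vyv^*=S(y)$. We
identify $A=A_S=\{v\}''$ with $L^\infty(\Tb)$ so that $v(s)=e(s)$. The right and left actions of $A$ on
$L^2(M)$ have a joint functional calculus $w\mapsto\Phi\cdot w$, for bounded Borel functions $\Phi(s,t)$ on
$\Tb^2$, in which $g(t)g'(s)\cdot w=gwg'$. We have $\|\Phi\cdot w\|_2^2=\int|\Phi|^2d\mu_w$ for a finite
measure $\mu_w$. For $y\in C$, the measure $\mu_{yv^k}$ is the image of $ds\,d\sigma_y(\chi)$ under
$(s,\chi)\mapsto(s,s+\chi)$.

For background on joinings see \cite{G}. The self-joinings $\nu$ of $(C,S)$ form a compact metrizable convex
set. The Markov operator $\Psi_\nu$ is defined by $\tau(y\Psi_\nu(y'))=\nu(y\otimes y')$, and convergence of
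joinings is weak convergence of these operators. We denote by $\nu_m$ the joining with Markov operator
$U_S^m$. Each $\nu$ defines a system containing two copies of $(C,S)$. Its crossed product $M_\nu$ is
generated by two trace preserving embeddings $\pi_0,\pi_1$ of $M$, which agree on $A$. The numbers
$$ \tau\big(\pi_{i_1}(w_1)\cdots\pi_{i_k}(w_k)\big), \qquad w_j\in M,\ i_j\in\{0,1\}, $$
are the {\em moments} of $\nu$. They are continuous affine functions of $\nu$. This is clear for $w_j$ in the
algebraic crossed product, and it follows in general from Kaplansky's density theorem, the approximation
being uniform in $\nu$. For $\nu_m$ we may take $\pi_0=\id$ and $\pi_1=\Ad(v^m)$.

Write $L^2(C)\ominus\Cb=\int^\oplus H_\chi\,d\sigma_S(\chi)$. Vectors $w\in L^2(M)\ominus L^2(A)$ are then
sections $w(s,\chi)\in H_\chi$, with $(yv^k)(s,\chi)=e(ks)y_\chi$. For the product joining and $w,w'\in M$
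orthogonal to $A$, the analogous sections with values in $H_\chi\otimes H_{\chi'}$ are
\begin{equation}\label{sections}
\begin{aligned}
\big(\pi_0(w)\pi_1(w')\big)(s,\chi,\chi') &= w(s+\chi',\chi)\otimes w'(s,\chi'),\\
\big(\pi_1(w')\pi_0(w)\big)(s,\chi,\chi') &= w(s,\chi)\otimes w'(s+\chi,\chi').
\end{aligned}
\end{equation}
One checks this on monomials $yv^k$ and passes to bounded limits.

Let $S$ be weakly mixing. We denote by $\Sc$ the weak$^*$ closure of $\{e(m\chi):m\in\Zb\}$ in
$L^\infty(\sigma_S)$, and by $\Sc_\infty$ the set of limit points as $|m|\to\infty$. Multiplication is
separately continuous, so $\Sc$ is a compact semigroup and $\Sc_\infty$ is a closed ideal in it. Both are
closed under complex conjugation and contain $0$. Real elements of $\Sc$ are even functions. The system is
{\em rigid} if $1\in\Sc_\infty$. It is {\em mildly mixing}, \cite{FW}, if $\Sc_\infty$ has no non-zero
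idempotent. Since $|\psi|^{2N}\to1_{\{|\psi|=1\}}$, the latter means that $|\psi|<1$ almost everywhere for
each $\psi\in\Sc_\infty$.

We use two classical facts. By Wiener's lemma, for a finite measure $\sigma$ on $\Tb$ the Ces\`aro means of
$\hat\sigma(k)$ tend to $\sigma(\{0\})$, and those of $|\hat\sigma(k)|^2$ tend to zero exactly when $\sigma$
is continuous. By Weil's lemma, \cite[Theorem 9.1]{HR}, a locally compact group with a dense cyclic subgroup
is discrete or compact.

Finally, $\omega$ is a free ultrafilter on the positive integers and $N^\omega$ is the tracial ultrapower of
$N$. The ultrapower of an algebra $L^\infty(\Omega,\mu)$ depends only on the class of the probability
measure $\mu$. We treat its elements as random variables.

\section{Circle actions and admissible joinings}

From now on, $u$ is a second Haar unitary generating $A$. Thus $u(s)=e(\phi(s))$ for a measure preserving
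Borel bijection $\phi$ of $\Tb$, and we put $s\oplus\kappa=\phi^{-1}(\phi(s)+\kappa)$. By a {\em $u$-action}
on the crossed product $M$ of a system we mean a continuous, trace preserving action $\alpha$ of $\Tb$ such
that $\alpha_\kappa(u)=e(\kappa)u$. For such an action we have $\alpha_\kappa(g)(s)=g(s\oplus\kappa)$ for
$g\in A$, and
\begin{equation}\label{covariance}
\alpha_\kappa(\Phi\cdot w)=\Phi(s\oplus\kappa,t\oplus\kappa)\cdot\alpha_\kappa(w).
\end{equation}

Suppose that a $u$-action exists. Let $\sigma$ be a symmetric probability measure of maximal spectral type,
either on $L^2(C)\ominus\Cb$ or on $L^2(C)$. The law of $(s,s+\chi)$ under $ds\,d\sigma(\chi)$ represents the
spectral type of the bimodule $L^2(M)\ominus L^2(A)$ or $L^2(M)$, respectively. We call pairs with this
measure class {\em edges}. By (\ref{covariance}), the class is invariant under
$(s,t)\mapsto(s\oplus\kappa,t\oplus\kappa)$. Averaging over $\kappa$, we find a symmetric probability measure
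$\rho$ such that the law of $(s,s\oplus\kappa)$ under $ds\,d\rho(\kappa)$ lies in the same class. For almost
every $s$, the laws of $s+\chi$ and $s\oplus\kappa$ are therefore equivalent. In particular, $\rho$ is
continuous whenever $\sigma$ is.

A {\em parallelogram} is a quadruple
$$ (s_1,s_2,s_3,s_4)=\big(s,\ s\oplus\kappa,\ s\oplus(\kappa+\kappa'),\ s\oplus\kappa'\big), $$
distributed according to $ds\,d\rho(\kappa)\,d\rho(\kappa')$. Given one vertex, its two neighbours are
independent. This gives the following link between the two group structures on $\Tb$.

\medskip\noindent
(P)\quad {\em The joint law of any three cyclically consecutive vertices of a parallelogram is equivalent to
that of $(s,s+\chi,s+\chi+\chi')$ under $ds\,d\sigma(\chi)\,d\sigma(\chi')$.}

\begin{definition}\rm
A self-joining is {\em admissible} for a $u$-action $\alpha$ if, for each $\kappa\in\Tb$, its moments do not
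change when every $w_j$ is replaced by $\alpha_\kappa(w_j)$.
\end{definition}

Equivalently, there is a $u$-action on $M_\nu$ which makes $\pi_0$ and $\pi_1$ equivariant. Admissible
joinings form a compact convex set containing $\nu_0$.

\begin{proposition}\label{reduction}
Let $S$ be weakly mixing. If the product joining is admissible for some $u$-action on $M$, then $u$ is a
scalar multiple of $v$ or of $v^*$.
\end{proposition}
{\em Proof.}
Fix $\kappa$ and put $a=\alpha_\kappa(v)$. By admissibility, $\pi_0(\alpha_\kappa(C))$ commutes with
$\pi_1(\alpha_\kappa(C))$. Thus the two sections in (\ref{sections}) coincide for all
$w,w'\in\alpha_\kappa(C\ominus\Cb)$. We may replace $w$ by $awa^*$, which multiplies $w(s,\chi)$ by
$a(s+\chi)\overline{a(s)}$. It follows that
$$ a(s+\chi+\chi')\overline{a(s+\chi')}=a(s+\chi)\overline{a(s)} $$
almost everywhere on the set where $w(s,\chi)\otimes w'(s+\chi,\chi')\neq0$. Countably many such sets cover
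almost everything, because $\alpha_\kappa(C\ominus\Cb)A$ is total in $L^2(M)\ominus L^2(A)$. By ergodicity,
$a(s+\chi)\overline{a(s)}$ is constant in $s$ for almost every $\chi$. Hence $a$ is an eigenfunction of an
irrational translation, that is, a multiple of some $v^k$. The integer $k$ depends continuously on $\kappa$,
so $k=1$. Therefore $v$ is an eigenvector of $\alpha|_A$, and so it is a multiple of a power of $u$. The
exponent is $\pm1$, since $v$ generates $A$.
\hfill$\Box$

\begin{lemma}\label{criterion}
Let $\alpha$ be a $u$-action on the crossed product $M$ of any system, and let $\nu_{m_n}\to\nu$. Suppose that
for some irrational $\kappa$ the unitaries $c_n=\alpha_\kappa(v^{m_n})v^{-m_n}$ satisfy $\|[c_n,w]\|_2\to0$
for all $w\in M$. Then $\nu$ is admissible.
\end{lemma}
{\em Proof.}
We have $\|\alpha_\kappa(v^{m_n}wv^{-m_n})-v^{m_n}\alpha_\kappa(w)v^{-m_n}\|_2\to0$. Since $\alpha_\kappa$
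preserves the trace, it preserves the moments of $\nu$. The elements of $\Tb$ with this property form a
closed subgroup.
\hfill$\Box$

\section{Transformations with a rigid factor}

In this section $S$ is weakly mixing, $\alpha$ is a $u$-action on $M$, and $\sigma=\sigma_S$. For
$\psi\in\Sc$ and adjacent vertices of a parallelogram we write $\psi_{ij}=\psi(s_j-s_i)$. Let $a=v^m$, put
$a_i=a(s_i)$, and let $m$ run through a sequence with $e(m\chi)\to\psi$. By (P), for consecutive vertices
$s_i,s_j,s_k$ we have the weak$^*$ limits
\begin{equation}\label{twostep}
a_j\bar a_i\to\psi_{ij}, \qquad a_k\bar a_i\to\psi_{ij}\psi_{jk}.
\end{equation}

\begin{lemma}\label{common}
If $\psi\in\Sc$ and $\psi\geq0$, then there is a function $\tilde\psi$ such that
$\psi((s\oplus\kappa)-s)=\tilde\psi(\kappa)$ for almost all $s$ and $\rho$-almost all $\kappa$.
\end{lemma}
{\em Proof.}
We may assume $\psi\neq0$. Applying (\ref{twostep}) to the two diagonals, we get
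$\psi_{12}\psi_{23}=\psi_{14}\psi_{34}$ and $\psi_{12}\psi_{14}=\psi_{23}\psi_{34}$. Hence
$$ \psi_{12}^2\psi_{14}=\psi_{12}\psi_{23}\psi_{34}=\psi_{34}^2\psi_{14}. $$
So, for almost every $\kappa$, the function $s\mapsto\psi((s\oplus\kappa)-s)$ takes equal values at the ends
of almost every edge $(s,s+\chi)$ with $\psi(\chi)>0$. It is thus invariant under an irrational translation.
\hfill$\Box$

\medskip
Put $\Delta=v(s_1)\overline{v(s_2)}v(s_3)\overline{v(s_4)}$, a function on the space of parallelograms. Let
$\Tc$ be the weak$^*$ closure of the set of pairs $(e(m\chi),\Delta^m)$, $m\in\Zb$. Like $\Sc$, it is a compact
semigroup closed under complex conjugation.

\begin{lemma}\label{secondorder}
Let $\psi\in\Sc$, $\psi\geq0$, and put $\ell=1-\tilde\psi$. For each $N\geq1$ there is a function $h_N$ such
that $(\psi^{2N},h_N)\in\Tc$ and
$$ 0\leq 1-h_N\leq16N\,\ell(\kappa)\ell(\kappa'). $$
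\end{lemma}
{\em Proof.}
Choose a sequence of exponents $m$ along which $(e(m\chi),\Delta^m)\to(\psi,h)$ for some $h$. The identity
$a_1a_3-a_2a_4=a_1(a_1-a_2+a_3-a_4)-(a_2-a_1)(a_4-a_1)$ gives
$$ |\Delta^m-1|^2\leq2|a_1-a_2+a_3-a_4|^2+2|a_2-a_1|^2|a_4-a_1|^2. $$
By (\ref{twostep}), the function $|a_1-a_2+a_3-a_4|^2$ tends weak$^*$ to
$$ 4-4\tilde\psi(\kappa)-4\tilde\psi(\kappa')+4\tilde\psi(\kappa)\tilde\psi(\kappa')
   =4\ell(\kappa)\ell(\kappa'). $$
By (P), the function $|a_2-a_1|^2|a_4-a_1|^2$ has the same limit. Therefore
$1-|h|\leq1-\re h\leq8\ell(\kappa)\ell(\kappa')$, and we take $h_N=|h|^{2N}$.
\hfill$\Box$

\begin{lemma}\label{minimalrigid}
Suppose that $S$ is rigid, and that each $\psi\in\Sc$ satisfies either $|\psi|=1$ almost everywhere or
$|\psi|<1$ almost everywhere. Then the product joining is admissible.
\end{lemma}
{\em Proof.}
The unimodular elements of $\Sc$ form a topological group $\Gc$, since on them the weak$^*$ and $L^2$
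topologies agree. Suppose that $\sup\{\|\psi\|_2:\psi\in\Sc\setminus\Gc\}<1$. Then $\Gc$ is open in $\Sc$, hence
locally compact. It has a dense cyclic subgroup, and by rigidity it is not discrete. By Weil's lemma it is
compact, so $\Gc=\Sc$, which is absurd as $0\in\Sc$. Taking squared moduli, we conclude that there are
$\psi_i\in\Sc$ with $0\leq\psi_i<1$ and $\psi_i\to1$ in measure. The functions $\ell_i=1-\tilde\psi_i$ are then
strictly positive almost everywhere, and $\int\ell_i\,d\rho\to0$.

Fix $0<\epsilon<1$. Choose $t_i$ with $\rho(\ell_i<t_i)\leq\epsilon\leq\rho(\ell_i\leq t_i)$, so that
$0<t_i\leq1$. Put $F_i=\{\ell_i\leq t_i\}$ and $N_i=\lceil1/(\epsilon t_i)\rceil$. Then
\begin{equation}\label{quantile}
\int\tilde\psi_i^{2N_i}d\rho\leq\epsilon+\exp(-2/\epsilon), \qquad N_it_i\int\ell_i\,d\rho\to0.
\end{equation}
By Lemma \ref{secondorder} we can choose integers $m_i$ such that $e(m_i\chi)-\psi_i^{2N_i}\to0$ weak$^*$ and
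$\int_{F_i}r_i\,d\rho\to0$, where
$$ r_i(\kappa)=\iint\big(1-\re\Delta^{m_i}\big)\,ds\,d\rho(\kappa'). $$
After passing to a subsequence, we have $\sum_i\int_{F_i}r_i\,d\rho<\infty$, and $e(m_i\chi)$ converges to some
$\psi^{(\epsilon)}\geq0$. Now $\rho(\limsup F_i)\geq\epsilon$ and $\rho$ is continuous. Hence there is an
irrational $\kappa$ with $r_i(\kappa)\to0$ along a further subsequence.

For $c_i=\alpha_\kappa(v^{m_i})v^{-m_i}$ we have $c_i(s\oplus\kappa')\overline{c_i(s)}=\Delta^{m_i}$. Thus
$c_i(t)-c_i(s)\to0$ in measure on the edges, and so $\|[c_i,w]\|_2\to0$ for all $w\in M$. By
Lemma \ref{criterion}, the joining whose Markov operator is $\psi^{(\epsilon)}(U_S)$ on $L^2(C)\ominus\Cb$ is
admissible. By (\ref{quantile}), $\psi^{(\epsilon)}\to0$ in measure as $\epsilon\to0$. So these joinings
converge to the product joining.
\hfill$\Box$

\begin{proposition}\label{rigidcase}
If $S$ is weakly but not mildly mixing and $M$ has a $u$-action, then $u$ is a scalar multiple of $v$ or of
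$v^*$.
\end{proposition}
{\em Proof.}
Let $1_F\in\Sc_\infty$ be a non-zero idempotent, say $e(m_n\chi)\to1_F$. The Markov operator of
$\nu_F=\lim\nu_{m_n}$ is an orthogonal projection. It is therefore the conditional expectation onto an
invariant subalgebra $C_F$, and $L^2(C_F)\ominus\Cb$ is the spectral subspace of $F$. By Lemma \ref{common},
the edges $(s,s+\chi)$ with $\chi\in F$ are the edges $(s,s\oplus\kappa)$ with $\kappa$ in some set
$\tilde F$. This has two consequences. First, $C_F\rtimes\Zb$ is $\alpha$-invariant, by (\ref{covariance}).
Second, since $e(m_n\chi)\to1$ in measure on $F$, along a subsequence we have
$\|\alpha_\kappa(v^{m_n})-v^{m_n}\|_2\to0$ for almost all $\kappa\in\tilde F$. So $\nu_F$ is admissible, by
Lemma \ref{criterion}.

If some sequence of non-zero idempotents of $\Sc_\infty$ decreases to $0$, then the product joining is
admissible and Proposition \ref{reduction} applies. Otherwise, the infimum of every chain of non-zero
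idempotents is non-zero, being the infimum of a countable subchain. Zorn's lemma gives a minimal non-zero
idempotent $1_F\in\Sc_\infty$. The system $(C_F,S)$ is weakly mixing and rigid, and its semigroup is
$\Sc|_F$. For $\psi\in\Sc$, the idempotent $1_F1_{\{|\psi|=1\}}\in\Sc_\infty$ equals $0$ or $1_F$. We may thus
apply Lemma \ref{minimalrigid} and Proposition \ref{reduction} to $C_F\rtimes\Zb$.
\hfill$\Box$

\section{Mildly mixing transformations}

Throughout this section $(C,S)$ is mildly mixing, $(D,R)$ is a system containing it, and $\alpha$ is a
$u$-action on $K=D\rtimes\Zb$. We do not assume that $R$ is ergodic. Call a self-joining of $(D,R)$
{\em contracting} if its Markov operator is $\psi(U_R)$, for a Borel function $\psi$ with $|\psi|<1$
almost everywhere with respect to $\sigma_S$. The five lemmas below show that an admissible contracting
self-joining always exists.

Fix a countable, unital, $\|\cdot\|_2$-dense $*$-subalgebra $D_0\subseteq D$ over $\Qb+i\Qb$, and list its
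self-adjoint elements as $y_1,y_2,\ldots$. Choose $c_i>0$ such that $\sum c_i\|y_i\|^2<\infty$ and
$\sigma=\sum c_i\sigma_{y_i}$ is a probability measure. Then $\sigma$ is symmetric and of maximal spectral
type on $L^2(D)$, and each $\sigma_y$ with $y\in D_0$ is dominated by a multiple of $\sigma$. For $g\in A$ put
\begin{equation}\label{markov}
Pg=\sum_ic_iE_A(y_igy_i), \qquad\text{so that}\quad (Pg)(s)=\int g(s+\chi)\,d\sigma(\chi).
\end{equation}
Let $\lambda=\limsup_{k\to\infty}\hat\sigma(k)$. Since $1\in D_0$, we have $\lambda\geq\sigma(\{0\})>0$. Choose
$m_n\to\infty$ with $\hat\sigma(m_n)\to\lambda$, and set
$$ d_n(\kappa)=2-2\,|\la\alpha_\kappa(v^{m_n}),v^{m_n}\ra|. $$

\begin{lemma}\label{uniform}
If the functions $d_n$ are equicontinuous at $0$, then $(D,R)$ has an admissible contracting self-joining.
\end{lemma}
{\em Proof.}
Consider the probability distributions $k\mapsto|\la v^{m_n},u^k\ra|^2$ on $\Zb$. Their symmetrizations have
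characteristic functions $(1-d_n/2)^2$, and hence form a tight family. So the distributions themselves become
tight after translation by their medians $k_n$. This means that $\{u^{-k_n}v^{m_n}\}$ is precompact in
$L^2(A)$. Pass to a convergent subsequence for which $m_n'=m_{n+1}-m_n\to\infty$. Then
$\|v^{m_n'}-u^{k_{n+1}-k_n}\|_2\to0$. Any limit point of $\nu_{m_n'}$ is admissible by Lemma \ref{criterion},
and contracting by mild mixing.
\hfill$\Box$

\medskip
In Lemmas \ref{thin}--\ref{graded} we assume that equicontinuity fails. After passing to a subsequence, there
are $\delta_0>0$ and $\kappa_n\to0$ with $d_n(\kappa_n)\geq\delta_0$. We fix the unitary
$a=(v^{m_n})\in A^\omega$.

For $0<\delta<\delta_0$, the intermediate value theorem provides $\kappa_n'\to0$ with
$d_n(\kappa_n')=\delta$. The automorphism $\theta=(\alpha_{\kappa_n'})$ of $K^\omega$ preserves $A^\omega$ and
fixes $K$ point-wise. By (\ref{markov}), it commutes with $P$ on $A^\omega$. Let $b$ be $\theta(a)a^*$,
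multiplied by a scalar of modulus one so that $\tau(b)\geq0$. Put $\eta=b-1$ and $f=|\eta|$. Then
$\|\eta\|_2^2=\delta$ and $\tau(\eta)=-\delta/2$. Applying $\theta$ to the relations $Pa=\lambda a$ and
$[y,a^jy'a^{-j}]=0$, we obtain
\begin{equation}\label{relations}
P(\eta a)=\lambda\eta a, \qquad [\,y,\ b^ja^jy'a^{-j}b^{-j}\,]=0 \quad (y,y'\in D,\ j\in\Zb).
\end{equation}
The elements $b,\eta,f$ depend on $\delta$, while $a$ does not. The symbols $o$ and $O$ refer to $\delta\to0$.

\begin{lemma}\label{thin}
We have $\lim_{t\to0}\sup_\delta\,\delta^{-1}\tau(f^21_{\{f\leq t\}})=0$. In particular,
$\|f\|_1=o(\sqrt\delta)$ and $\inf_\delta\delta^{-1}\tau(f^4)>0$.
\end{lemma}
{\em Proof.}
Fix a non-scalar self-adjoint $y\in C$ with $\|y\|\leq1$, and put $h_k=(y-S^k(y))^2$. By mild mixing,
$c=\inf_{k\neq0}\tau(h_k)>0$. Let $\partial_j(w)=[y,[a^jya^{-j},w]]$. The element $|b^{\pm j}-1\mp j\eta|$ is
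dominated by a constant multiple of $f^2$. Hence (\ref{relations}) gives $\|\partial_j(\eta)\|_1\leq C_j\delta$
for $j\neq0$, with $C_j$ independent of $\delta$.

The map $E_{A^\omega}\circ\partial_j^2$ on $A^\omega$ is bounded for $\|\cdot\|_1$. In the $n$-th coordinate it
multiplies $v^k$ by $\tau(h_kS^{jm_n}(h_k))\in[0,16]$. Take $N>32/c^2$ and put
$$ L=\frac1{16N^2}\sum_{\substack{1\leq i,j\leq N\\ i\neq j}}E_{A^\omega}\circ\partial_{i-j}^2. $$
Since $\|N^{-1}\sum_jS^{jm_n}(h_k)\|_2^2\geq\tau(h_k)^2$, the multiplier of $L$ lies between $c^2/32$ and $1$
at each $k\neq0$. Moreover, $L1=0$, and $\delta^{-1}\|L\eta\|_1$ is bounded. So, for every $l$, we can write
$$ \eta=(1-L)^l(\eta-\tau(\eta))+\eta', \qquad \|\eta'\|_1\leq C_l'\delta. $$
Taking the inner product with $\eta1_{\{f\leq t\}}$, we get
$\tau(f^21_{\{f\leq t\}})\leq(1-c^2/32)^l\delta+tC_l'\delta$. This proves the first claim. The others follow
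from $\|f\|_1\leq\|f1_{\{f\leq t\}}\|_2+\delta/t$ and $\tau(f^4)\geq t^2\tau(f^21_{\{f>t\}})$.
\hfill$\Box$

\medskip
Let $s$ be uniform on $\Tb$ and let $\chi,\chi_1,\ldots,\chi_N$ have law $\sigma$, all being independent. We
write $\Eb$ and $\Pb$ for expectation and probability in the ultrapower of this probability space. Put
$z=(e(m_n\chi))$ and $z_i=(e(m_n\chi_i))$, so that $a(s+\chi)=za(s)$. For $g\in A^\omega$, each of the variables
$g(s)$ and $g(s+\chi)$ is independent of $z$.

\begin{lemma}\label{atom}
The law of $z$ has exactly one atom, located at $1$. Furthermore,
$$ \Eb\big[f(s)f(s+\chi)1_{\{z\neq1\}}\big]=o(\delta), \qquad
   \Eb\big[|\eta(s+\chi)-\eta(s)|^21_{\{z=1\}}\big]=o(\delta). $$
\end{lemma}
{\em Proof.}
For each $\epsilon>0$, we have $P\leq\lambda+\epsilon$ on the orthogonal complement of finitely many $v^k$.
Also $\la f,v^k\ra=o(\sqrt\delta)$, by Lemma \ref{thin}. On the other hand,
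$\la Pf,f\ra\geq|\la P(\eta a),\eta a\ra|=\lambda\delta$. So the spectral measure of $P$ at the unit vector
$f/\sqrt\delta$ converges to the point mass at $\lambda$. Thus, for every $j\geq0$,
\begin{equation}\label{eigen}
\|P^jf-\lambda^jf\|_2=o(\sqrt\delta).
\end{equation}

Write $\eta=qf$ with $q$ unitary, and note that $\re q=-f/2$ where $f>0$. Fix $N$. For
$I\subseteq\{1,\ldots,N\}$ put $s_I=s+\sum_{i\in I}\chi_i$ and $z_I=\prod_{i\in I}z_i$. Consider the weight
$W=f(s)f(s+\chi_1+\cdots+\chi_N)$, which has mean $\lambda^N\delta+o(\delta)$. Let $j=|I|$. Integrating out the
steps outside $I$, and using (\ref{eigen}) and (\ref{relations}), we obtain
$$ \begin{aligned}
\Eb\big[W\big(1-\re z_Iq(s_I)\overline{q(s)}\big)\big]
 &=\lambda^{N-j}\big(\la P^jf,f\ra-\la P^j(\eta a),\eta a\ra\big)+o(\delta)=o(\delta),\\
\Eb\big[W1_{\{f(s_I)\leq t\}}\big]
 &=\tau\big((P^jf)(P^{N-j}f)1_{\{f\leq t\}}\big)=\lambda^N\tau(f^21_{\{f\leq t\}})+o(\delta).
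\end{aligned} $$
Take any limit in law, as $\delta\to0$, of $(q(s),z_1,\ldots,z_N)$ under the probability with density
$W/\Eb W$. By these two estimates and Lemma \ref{thin}, in the limit all the points $\bar z_Iq(s)$ lie almost
surely in the open left half of the unit circle. Take their arguments in $(\pi/2,3\pi/2)$, and take
$\arg z_i\in(-\pi,\pi]$. Adding $i$ to $I$ then changes the argument by exactly $-\arg z_i$. Comparing
$I=\{i:\arg z_i>0\}$ with its complement, we find $\sum_i|\arg z_i|<\pi$. By symmetry, the mean of
$|\arg z_1|$ in the limit is at most $\pi/N$. But (\ref{eigen}) gives
$$ \Eb\big[W|\arg z_1|\big]=\lambda^{N-1}\Eb\big[f(s)f(s+\chi)|\arg z|\big]+o(\delta). $$
Since $N$ is arbitrary, $\Eb[f(s)f(s+\chi)|\arg z|]=o(\delta)$. By the Cauchy--Schwarz inequality, the event
$0<|\arg z|<\epsilon$ contributes at most $\delta\,\Pb(0<|\arg z|<\epsilon)$ to $\Eb[f(s)f(s+\chi)]$. This
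probability tends to zero with $\epsilon$, and the first estimate of the lemma follows.

Let $\lambda_0=\Pb(z=1)$. We have $\Eb z^j=\lim_\omega\hat\sigma(jm_n)\leq\lambda$ for $j\neq0$, so
$\lambda_0\leq\lambda$ by Wiener's lemma. The first estimate and the equality
$\Eb[z\eta(s+\chi)\overline{\eta(s)}]=\lambda\delta$ yield
$$ \Eb\big[|\eta(s+\chi)-\eta(s)|^21_{\{z=1\}}\big]=2(\lambda_0-\lambda)\delta+o(\delta). $$
Hence $\lambda_0=\lambda$, and the second estimate holds. Finally, the numbers $\Eb z^j-\lambda$, $j\neq0$, are
non-positive and have Ces\`aro limit $0$. So their squares have Ces\`aro limit $0$ as well, and the law of $z$
has no other atom.
\hfill$\Box$

\medskip
For $w\in K^\omega$, let $\bar w$ be the conditional expectation of $w$ onto $\{a\}'\cap K^\omega$, and put
$w^\circ=w-\bar w$. In the rest of this section the bar has only this meaning. By the mean ergodic theorem,
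$\bar w$ is the $\|\cdot\|_2$-limit of the Ces\`aro means of $a^jwa^{-j}$. In particular, $\bar y\in D^\omega$
for $y\in D$. Choose Borel sets $G_n\subseteq\Tb$ representing the projection
$1_{\{z=1\}}\in L^\infty(\sigma)^\omega$. For $w\in K$, the measure $\mu_w$ is absolutely continuous with respect
to the law of $(s,s+\chi)$. Therefore every bounded sequence $(\bar w_n)$ representing $\bar w$ satisfies
\begin{equation}\label{multiplier}
\lim_\omega\|\bar w_n-1_{G_n}(t-s)\cdot w\|_2=0.
\end{equation}

\begin{lemma}\label{reflection}
The map $\gamma(w)=\bar w-w^\circ$ is a trace preserving $*$-homomorphism from $K$ to $K^\omega$.
\end{lemma}
{\em Proof.}
We write $\approx$ for equality up to $o(\sqrt\delta)$ in $\|\cdot\|_2$. By Lemma \ref{atom} and
(\ref{multiplier}),
\begin{equation}\label{rules}
\eta\bar y\approx\bar y\eta, \qquad \eta y^\circ\eta\approx0 \qquad (y\in D_0).
\end{equation}
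Since $\eta^*=-b^*\eta$, the first relation holds for $\eta^*$ too, and in the second either factor $\eta$ may
be replaced by $\eta^*$.

Let $y,y',y''\in D_0$, and put $x=y^\circ$, $x'=a(y')^\circ a^*$ and $x''=(y'')^\circ$. These are commuting
elements of $D^\omega$, and $\eta x'\eta\approx0$. Relation (\ref{relations}) with $j=1$, together with
(\ref{rules}), gives $[x,bx'b^*]\approx0$. Expanding, we get
\begin{equation}\label{linear}
x\eta x'+xx'\eta^*\approx\eta x'x+x'\eta^*x.
\end{equation}
Multiplying this by $\eta$ on the left, or by $\eta^*$ on the right, we find
\begin{equation}\label{sides}
\eta^2xx'\approx\eta xx'\eta^*\approx xx'(\eta^*)^2.
\end{equation}
The same holds with $x''$ in place of $x$. For $\xi=x''x$, a direct computation gives
\begin{equation}\label{xi}
\bar\xi=\overline{y''y}-\overline{y''}\,\bar y, \qquad
\xi^\circ=(y''y)^\circ-\overline{y''}\,x-\bar y\,x''.
\end{equation}
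Hence $\eta\xi\eta\approx\eta^2\bar\xi$, by (\ref{rules}). Now multiply (\ref{linear}) on the left by
$\eta x''$. Using (\ref{rules}) and (\ref{sides}), we get
$\eta^2\bar\xi x'+\eta\xi x'\eta^*\approx\eta^2\xi x'$. That is,
$$ Z:=\eta^2\xi^\circ x'\approx\eta\xi x'\eta^*. $$
By (\ref{sides}) again, $Z\eta^*\approx\eta x''\eta xx'\eta^*\approx0$, and so $Z\eta\approx0$. Both $Z$ and
$\eta\xi x'$ have $\|\cdot\|_2$-norm $O(\sqrt\delta)$. Consequently,
$$ \|Z\|_2^2=\la Z,\eta\xi x'\eta^*\ra+o(\delta)=\la Z\eta,\eta\xi x'\ra+o(\delta)=o(\delta). $$
On the other hand, $\tau(gd)=\tau(g)\tau(d)$ for $g\in A^\omega$ and $d\in D^\omega$. Thus
$\|Z\|_2^2=\tau(f^4)\|\xi^\circ x'\|_2^2$. As $\xi^\circ x'$ does not depend on $\delta$, Lemma \ref{thin} forces
$\xi^\circ x'=0$.

Let $p\in D^\omega$ be the join of the supports of all $y^\circ$, $y\in D_0$. Let $p'$ be the join of the
supports of the elements $\overline{|y^\circ|^2}=\overline{|y|^2}-|\bar y|^2$, $y\in D_0$. Then $p'$ commutes
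with $a$, and $p\leq p'$ by faithfulness of the expectation. Under $1-p$ we have $\bar y=y$ and
$\overline{|y|^2}=|y|^2$, whence $p'\leq p$. So $p$ commutes with $a$, and it is also the join of the supports
of all the elements $x'$. Thus $\xi^\circ p=0$. But $\xi^\circ=\xi^\circ p$ by (\ref{xi}), and so
$\xi^\circ=0$.

Now (\ref{xi}) shows that $\gamma(y''y)=\gamma(y'')\gamma(y)$. The map $\gamma$ is bounded, $*$-preserving,
trace preserving, $A$-bimodular and isometric for $\|\cdot\|_2$. Hence multiplicativity passes, one variable at
a time, from $D_0$ to $D$ and then to $K$.
\hfill$\Box$

\begin{lemma}\label{graded}
The formula $\nu(y\otimes y')=\tau(y\,\overline{y'})$ defines an admissible contracting self-joining of $(D,R)$.
\end{lemma}
{\em Proof.}
We have $\gamma(D)\subseteq D^\omega$ and $\gamma(v)=v$. Also $\tau(dv^k)=0$ for $d\in D^\omega$ and $k\neq0$.
So the pair $(\id,\gamma)$ realizes the moments of a self-joining $\nu'$, and $\nu=(\nu_0+\nu')/2$. By
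(\ref{multiplier}), $\Psi_\nu=\psi(U_R)$, where $\psi$ is the weak$^*$ limit of $1_{G_n}$ along $\omega$. If
$\psi_1=\lim_\omega e(m_n\chi)$, then $|1-\psi_1|\leq2(1-\psi)$. By mild mixing, $0\leq\psi<1$ almost everywhere
for $\sigma_S$, so $\nu$ is contracting.

If $\psi$ vanished $\sigma_S$-almost everywhere, we would have $\gamma(y)=2\tau(y)-y$ on $C$. This map is not
multiplicative, as one sees on a projection of trace $1/3$. Since $\sigma_S$ is continuous and
$\sigma_S\ll\sigma$, we conclude that
\begin{equation}\label{ergodic}
\int|e(k\chi)-1|^2\psi(\chi)\,d\sigma(\chi)>0 \qquad (k\neq0).
\end{equation}

It remains to show that $\nu'$ is admissible. Say that $w\in K$ has degree $d$ if
$\alpha_\kappa(w)=e(d\kappa)w$ for all $\kappa$. By Fej\'er approximation, it suffices to show that a moment of
$\nu'$ vanishes whenever its entries have degrees with non-zero sum. Lemma \ref{reflection} gives
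$$ w_1^\circ w_2^\circ=\overline{w_1w_2}-\bar w_1\bar w_2, \qquad
   w_1^\circ\bar w_2=(w_1w_2)^\circ-\bar w_1w_2^\circ. $$
These identities preserve total degree. By induction, they rewrite every word in elements $w=\bar w+w^\circ$
and $\gamma(w)=\bar w-w^\circ$ as a linear combination of words $\bar w_1\cdots\bar w_l$ and
$\bar w_1\cdots\bar w_{l-1}w_l^\circ$. Words of the second kind have trace zero. We must therefore prove that
$\tau(Z)=0$ for $Z=\bar w_1\cdots\bar w_l$, when the degrees of the $w_i$ have sum $d\neq0$.

In the ultrapower of the space of parallelograms, let $G_{ij}$ be the indicator of the event $a(s_i)=a(s_j)$.
For adjacent vertices it is represented by $1_{G_n}(s_j-s_i)$. By Lemma \ref{atom}, the event $z_1z_2=1$
coincides with $z_1=z_2=1$. So (P) gives $G_{12}G_{23}=G_{13}=G_{14}G_{34}$ and
$G_{12}G_{14}=G_{24}=G_{23}G_{34}$. All these products thus equal $G_{12}G_{23}G_{34}G_{14}$. In particular,
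\begin{equation}\label{closure}
G_{14}(G_{34}-G_{12})=0, \qquad G_{12}(G_{23}-G_{14})=0.
\end{equation}
Define projections $p_n^\kappa\in A$ by $p_n^\kappa(s)=1_{G_n}((s\oplus\kappa)-s)$. Let $w$ have degree $d'$.
Integrate the squares of the expressions in (\ref{closure}) against $d\mu_w(s_1,s_4)\,d\rho(\kappa)$, which is
absolutely continuous with respect to the law of a parallelogram. In view of (\ref{covariance}) and
(\ref{multiplier}), this gives
$$ \lim_\omega\int\|[p_n^\kappa,\bar w_n]\|_2^2\,d\rho(\kappa)=0, \qquad
   \lim_\omega\int\big\|\big(\alpha_\kappa(\bar w_n)-e(d'\kappa)\bar w_n\big)p_n^\kappa\big\|_2^2\,d\rho(\kappa)=0. $$
These two properties pass to products, the degrees being added. Hence they hold for $Z$ with $d'=d$.

Put $g=(g_n)=u^{-d}E_{A^\omega}(Z)$. Applying $E_A$ to the second property, we get
$\lim_\omega\int\|(\alpha_\kappa(g_n)-g_n)p_n^\kappa\|_2^2\,d\rho(\kappa)=0$. Since the two descriptions of the
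edges have the same measure class, this means that $(g(s+\chi)-g(s))1_{\{z=1\}}=0$. Taking the $k$-th Fourier
coefficient in $s$, we obtain
$$ |\la g,v^k\ra|^2\int|e(k\chi)-1|^2\psi(\chi)\,d\sigma(\chi)=0. $$
By (\ref{ergodic}), $g$ is orthogonal to $A\ominus\Cb$. Therefore $\tau(Z)=\tau(u^dg)=0$.
\hfill$\Box$

\begin{proposition}\label{mildcase}
If $S$ is mildly mixing, then the product joining is admissible for every $u$-action on $M=C\rtimes\Zb$.
\end{proposition}
{\em Proof.}
Let $(\xi_i)$ be an orthonormal basis of $L^2(C)\ominus\Cb$. The lower semicontinuous function
$\sum_i2^{-i}\|\Psi_\nu\xi_i\|_2^2$ attains its minimum over the admissible joinings at some $\nu$. Let $(D,R)$
be the system defined by $\nu$, and equip $K=M_\nu$ with the extended $u$-action. By Lemma \ref{uniform} or
Lemma \ref{graded}, $(D,R)$ has an admissible contracting self-joining $\nu'$, with Markov operator
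$\psi(U_R)$. Put
$$ \nu''(y\otimes y')=\nu'\big(\pi_0(y)\otimes\pi_1(y')\big), \qquad y,y'\in C. $$
The moments of $\nu''$ are moments of $\nu'$, and $\pi_0,\pi_1$ are equivariant. So $\nu''$ is an admissible
self-joining of $(C,S)$. Its Markov operator is $\psi(U_S)\Psi_\nu$. Now $\psi(U_S)$ strictly decreases the norm
of each non-zero vector in $L^2(C)\ominus\Cb$. By minimality, $\Psi_\nu\xi_i=0$ for all $i$, and thus $\nu$ is
the product joining.
\hfill$\Box$

\section{Conjugacy of the MASAs}

The preceding sections identify the implementing unitary. One more lemma is needed in order to recover the
transformation from it.

\begin{lemma}\label{sameunitary}
Let $(C,S)$ be weakly mixing and $M=C\rtimes\Zb$. Let $B\subseteq M$ be an abelian von Neumann subalgebra which
is normalized by $v$ and generates $M$ together with $v$. Assume that $\tau(xv^k)=0$ for $x\in B$ and $k\neq0$.
Then the system $(B,\Ad(v))$ is isomorphic to $(C,S)$. If $S$ is not rigid, then $g^*Bg=C$ for a unitary
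$g\in A$.
\end{lemma}
{\em Proof.}
Let $T=\Ad(v)|_B$. Multiplication identifies $L^2(M)\ominus L^2(A)$ both with
$(L^2(B)\ominus\Cb)\otimes L^2(A)$ and with $(L^2(C)\ominus\Cb)\otimes L^2(A)$. The resulting unitary commutes
with $1\otimes A$ and intertwines $U_T\otimes1$ with $U_S\otimes1$. So we may write
$L^2(B)\ominus\Cb=\int^\oplus H_\chi'\,d\sigma_S$, and there are unitaries $W(s,\chi):H_\chi'\to H_\chi$ such that
each $x\in B\ominus\Cb$ has the section $x(s,\chi)=W(s,\chi)x_\chi$.

By weak mixing, the product joining is a limit of joinings $\nu_m$. Since $v^mBv^{-m}$ commutes with $B$, it
follows that $\pi_0(B)$ commutes with $\pi_1(B)$. By (\ref{sections}), almost everywhere
$$ W(s+\chi',\chi)\otimes W(s,\chi')=W(s,\chi)\otimes W(s+\chi,\chi'). $$
Thus $W(s+\chi',\chi)$ is a scalar multiple of $W(s,\chi)$. By ergodicity and Fubini's theorem, we have
$W(s,\chi)=c(s,\chi)W_\chi$, where $W_\chi=W(s_0,\chi)$ for a suitable $s_0$ and $c$ is a measurable unimodular
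function. The displayed identity now says that the unitaries
$$ (V_\chi g)(s)=\overline{c(s,\chi)}\,g(s+\chi), \qquad g\in L^2(\Tb), $$
commute for almost all pairs $\chi,\chi'$. The essential range of $\chi\mapsto V_\chi$ therefore generates an
abelian von Neumann algebra. Realizing the $V_\chi$ as a jointly measurable family of functions on its
underlying measure space, we obtain their joint spectral measure $Q$. It is a projection valued measure on
the unitary group $\Uc$ of $L^\infty(\sigma_S)$, which is Polish in the $L^2$ metric.

For $g\in A$ with $\|g\|_2=1$, the map $\Psi_g(x)=E_C(g^*xg)$ from $B$ to $C$ is unital, positive, trace
preserving and equivariant. For $x\in B\ominus\Cb$ we have
\begin{equation}\label{conjugated}
(g^*xg)(s,\chi)=g(s)\overline{(V_\chi g)(s)}\,W_\chi x_\chi,
\end{equation}
and so $\Psi_g(x)_\chi=\la g,V_\chi g\ra W_\chi x_\chi$. Take $\beta$ in the support of $Q$. There are unit
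vectors $g_n$ with $\int\|V_\chi g_n-\beta(\chi)g_n\|_2^2\,d\sigma_S\to0$, and we may take them in $A$. Then
$\Psi_{g_n}$ converges strongly to a unitary $\Psi:L^2(B)\to L^2(C)$, which is again unital, positive, trace
preserving and equivariant. In the Schwarz inequality $|\Psi(x)|^2\leq\Psi(|x|^2)$ both sides have the same
trace, so equality holds. Hence $\Psi$ is an isomorphism of $(B,T)$ onto $(C,S)$.

Suppose that $S$ is not rigid. Then $\Gamma=\{e(k\chi):k\in\Zb\}$ is a discrete, hence closed, subgroup of
$\Uc$. Since $v^*V_\chi v=e(\chi)V_\chi$, conjugation by $v$ translates $Q$ by a generator of $\Gamma$. If
$F\subseteq\Uc$ is a $\Gamma$-invariant Borel set, then $Q(F)$ commutes with $v$ and so belongs to $A$. It also
commutes with almost all $V_\chi$, and therefore it is $0$ or $1$. As $\Uc/\Gamma$ is Polish, $Q$ is
concentrated on a single coset of $\Gamma$ and has an atom. So the $V_\chi$ have a common unit eigenvector $g$,
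and $|g|=1$ by ergodicity. For this $g$ the sections (\ref{conjugated}) do not depend on $s$, and they are
dense in $L^2(C)\ominus\Cb$. Thus $g^*Bg=C$.
\hfill$\Box$

\begin{theorem}\label{main}
Let $T$ and $S$ be weakly mixing invertible measure preserving transformations of non-atomic standard
probability spaces $X$ and $Y$. There exists an isomorphism $\Theta:M_T\to M_S$ with $\Theta(A_T)=A_S$ if and
only if $T$ is isomorphic to $S$ or to $S^{-1}$.

Every such $\Theta$ maps $v_T$ to a scalar multiple of $v_S$ or of $v_S^*$. If $S$ is not rigid, then
$\Theta(L^\infty(X))=gL^\infty(Y)g^*$ for a unitary $g\in A_S$.
\end{theorem}
{\em Proof.}
An isomorphism of $T$ with $S^{\pm1}$ clearly induces an isomorphism of the inclusions. Conversely, let
$\Theta$ be given. It preserves the trace, both algebras being factors. So $u=\Theta(v_T)$ is a Haar unitary
generating $A_S$, and $\Theta$ transports the dual action on $M_T$ to a $u$-action on $M_S$. If $S$ is mildly
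mixing we apply Propositions \ref{mildcase} and \ref{reduction}, and otherwise we apply
Proposition \ref{rigidcase}. In either case $u$ is a scalar multiple of $v_S$ or of $v_S^*$. Replacing $S$ by
$S^{-1}$ if necessary, we may assume the former. The remaining claims follow from Lemma \ref{sameunitary} with
$B=\Theta(L^\infty(X))$.
\hfill$\Box$

\medskip
In particular, entropy is an invariant of the MASA, as Neshveyev and St{\o}rmer anticipated in \cite{NS}.

\begin{corollary}
If $T$ and $S$ are weakly mixing and the inclusions $A_T\subseteq M_T$ and $A_S\subseteq M_S$ are isomorphic,
then $T$ and $S$ have the same entropy.
\end{corollary}

\begin{corollary}\label{autcor}
Let $T$ be weakly mixing and not rigid. Then every automorphism of $M_T$ which preserves $A_T$ is the
composition of an automorphism induced by an isomorphism of $T$ with $T^{\pm1}$, a dual automorphism, and
$\Ad(g)$ for a unitary $g\in A_T$.
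\end{corollary}
{\em Proof.}
By Theorem \ref{main}, after composing with some $\Ad(g^*)$ and a dual automorphism we obtain an automorphism
which preserves $L^\infty(X)$ and maps $v_T$ to $v_T^{\pm1}$.
\hfill$\Box$

\medskip
We finish with a comment on the scope of the result. The conjecture in \cite{NS} is stated for arbitrary
countable abelian groups, and we have treated only the case in which both groups are $\Zb$. Our arguments use
connectedness of $\Tb$ and the fact that its proper closed subgroups are finite. The latter fails for $\Tb^d$
with $d\geq2$, and we do not know whether the analogue of Theorem \ref{main} holds for all free weakly mixing
actions of $\Zb^d$.

\end{document}
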